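\documentclass[a4paper,1p,number,sort&compress,times]{elsarticle}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Rset}{\mathbb{R}}
\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\rmd}{{\rm d}}
\newcommand{\meas}{\mathop{\rm meas}\nolimits}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newdefinition{defi}{Definition}
\newdefinition{remark}{Remark}
\newdefinition{example}{Example}

\begin{document}

\begin{frontmatter}

\title{On isochronous islands for billiards inside ovals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The billiard inside an ellipse is integrable, and its periodic trajectories
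are dense because the frequency changes from one caustic to the next.
Treschev asked whether other billiards can be integrable on an open set
with a constant frequency, and how much of the phase space such a set can fill.
We answer both questions for smooth strictly convex planar tables.
Every table can be approximated in the $C^\infty$ topology by tables with
infinitely many open sets on which the dynamics is a rigid irrational rotation.
No symmetry is needed.
There are also tables in which a single rigid rotation governs all the phase
space but a part of arbitrarily small relative measure.
Hence tables with a nonconstant smooth first integral are dense,
and the closure of the periodic trajectories can have arbitrarily small
relative measure.
\end{abstract}

\begin{keyword}
billiard \sep integrable system \sep periodic trajectory \sep
Birkhoff conjecture \sep Abel equation
\MSC 37C83 \sep 37J35 \sep 37J40 \sep 58C15
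\end{keyword}

\end{frontmatter}

\section{Introduction}

The billiard inside an ellipse is a model integrable map.
Its phase space is filled by invariant curves, which correspond to confocal
caustics, and the trajectories that share a caustic close all together or not at all.
The Cayley conditions select the caustics for which they close.
These conditions were extended to ellipsoids by Dragovi\'c and
Radnovi\'c~\cite{DR1998} and put in polynomial form by
Ram\'{\i}rez-Ros~\cite{RR}.
Their solutions are dense, because the frequency varies with the
caustic~\cite{CR,DR2019}.

The main question of the subject is how much of this picture belongs to
ellipses alone.
The Birkhoff--Poritsky conjecture~\cite{Poritsky} asserts that no other convex
billiard is integrable.
It has been confirmed for totally integrable tables~\cite{Bialy},
near ellipses~\cite{ADK,KS}, for centrally symmetric tables~\cite{BM},
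and for polynomial integrals~\cite{Glutsyuk}.
Two recent preprints~\cite{OpenAI1,OpenAI2} treat tables whose boundary has a
neighbourhood foliated by caustics.
All these results assume either an algebraic integral or many invariant curves
that go around the phase cylinder.
They do not cover integrability on an arbitrary open set.

Treschev~\cite{T2013,T2015,T2017} proposed a kind of integrability that never
occurs in an ellipse.
He asked for a table whose billiard map is conjugate to a rigid rotation near a
two-periodic orbit, and he solved the problem in formal power series for tables
with two axes of symmetry.
Wang and Zhang~\cite{WZ} proved Gevrey bounds for those series.
Koval~\cite{Koval} showed that the analogous series typically diverge if one
drops a symmetry and prescribes the odd coefficients and the normal form.
A formal solution is the Taylor series of some smooth table, but that gives a
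conjugacy only up to a flat error, and so it says nothing about open sets.
Treschev also asked which fraction of the phase space the rotation domain can
occupy, and reported numerical values above one half~\cite[Section 1]{T2017}.

We call \emph{oval} a closed $C^\infty$ curve with positive curvature,
and \emph{isochronous island} a disc on which an iterate of the billiard map is
smoothly conjugate to an irrational rotation.
We will prove that such islands exist, that they are common, and that they can be
very large:
\begin{itemize}
\item
Every oval can be given infinitely many isochronous islands by an arbitrarily
$C^\infty$-small change supported in an arbitrarily short arc.
The islands accumulate at every point of the boundary circle $\varphi=0$ of the
phase cylinder (Theorem~\ref{thm:Dense}).
\item
For every $\varepsilon>0$ there is an oval with two axes of symmetry and a
two-periodic isochronous island whose orbit fills more than a fraction
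$1-\varepsilon$ of the phase space (Theorem~\ref{thm:Thin}).
\end{itemize}

The first result shows that integrability on an open set puts no restriction on
the shape of a smooth table, up to a $C^\infty$-small error.
This is so even if the open set accumulates along the whole boundary,
in sharp contrast with the rigidity theorems quoted above.
The second result answers Treschev's question on the measure in the smooth class:
the supremum of the fraction is one.
Both results bear on periodic trajectories, since an isochronous island contains
only one.
The ovals whose periodic trajectories are not dense form a dense set,
and in the second result all periodic trajectories lie in a closed set of relative
measure less than $\varepsilon$.

The two results come from one theorem on discrete Lagrangians with a small time
step (Theorem~\ref{thm:General}).
If the limit flow is isochronous on a closed disc, then a small correction of one
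piece of the table makes the discrete system exactly isochronous on the whole disc.
We work with the Lagrangian form of the conjugacy equation, as Levi and
Moser did~\cite{LM}.
The use of the averaged Lagrangian to determine the table is due to
Treschev~\cite{T2017}, and Wang and Zhang~\cite{WZ} built it into a Newton scheme.
In their scheme the operator that gives the correction of the table is unbounded.
The main new point here is that, in suitable coordinates, this correction solves
a Volterra equation, with a fixed loss of derivatives, on a disc of any size, and
without any symmetry.
The second new point is that the scheme is uniform as the rotation angle tends
to zero.

Our ovals are smooth and planar.
We make no claim about the convergence of Treschev's series, about analytic tables,
or about higher dimensions.

The paper is arranged as follows.
Section~\ref{sec:Preliminaries} collects notation and known tools.
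The isochrony condition is written as a functional equation in
Section~\ref{sec:Lagrangian}.
Its averaged part is solved in Section~\ref{sec:Abel}, and the full equation in
Section~\ref{sec:General}.
The solution is applied to thin ovals in Section~\ref{sec:Thin} and to almost
glancing trajectories of arbitrary ovals in Section~\ref{sec:Glancing}.

\section{Preliminaries}
\label{sec:Preliminaries}

Let $Q$ be an oval with arc-length parameter $\sigma$.
The billiard map $T$ acts on the cylinder $\cP = Q \times (0,\pi)$,
where $\varphi \in (0,\pi)$ is the angle between the trajectory and $Q$.
It preserves the measure $\sin\varphi\,\rmd\sigma\,\rmd\varphi$,
so $\meas\cP$ is twice the length of $Q$.
If $s$ and $s'$ are any parameters of two consecutive impact points,
this measure is $|\partial_s\partial_{s'}l|\,\rmd s\,\rmd s'$,
where $l(s,s')$ is the length of the chord.

Fix $\rho>0$. We write $z=(x,y)$ and
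\[
D = \{ x^2+y^2 \le \rho^2 \},\qquad I = [-2\rho,2\rho],\qquad
R_\theta(x,y) = (x\cos\theta + y\sin\theta,\; y\cos\theta - x\sin\theta).
\]
The rotations $R_\theta$ are the flow of $\partial_\theta = y\partial_x - x\partial_y$.

\begin{defi}
An \emph{isochronous island} of period $q$ is the image $\cD$ of a smooth embedding
$\Phi : D \to \cP$ such that $\cD,T(\cD),\ldots,T^{q-1}(\cD)$ are pairwise disjoint
and $T^q\circ\Phi = \Phi\circ R_\beta$, with $\beta/2\pi$ irrational.
The union of these $q$ discs is the \emph{orbit} of the island,
and $\Phi(0)$ is its \emph{centre}.
\end{defi}

The centre is the only periodic point of an island.
Any smooth function of $x^2+y^2$ that vanishes near $\partial D$ gives a smooth
first integral of $T$ on the whole of $\cP$: we carry it to the orbit of the island
and extend it by zero.

We will need the normal form of $T$ near the boundary.
It was found by Lazutkin~\cite{Lazutkin} to any finite order.
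The version below is the interpolating Hamiltonian of Marvizi and
Melrose~\cite[Section 3]{MM}, written in action-angle variables.

\begin{thm}[Lazutkin, Marvizi--Melrose]
\label{thm:NormalForm}
There are smooth coordinates $(X,Y) \in \Rset/\Zset \times [0,Y_0)$ on a
neighbourhood of $\{\varphi=0\}$ in $Q\times[0,\pi)$ such that $Y/\varphi$ is smooth
and positive, and $T(X,Y) = (X+Y,Y) + {\rm O}(Y^\infty)$.
The remainder is smooth and vanishes to infinite order at $Y=0$.
\end{thm}

The symbol $\|\cdot\|_k$ denotes the $C^k$ norm on $D$ or on a compact interval.
The following estimates are standard; see~\cite[Part II]{Hamilton}.
The norms are log-convex in $k$, up to constants (interpolation), and
\begin{equation}\label{eq:Calculus}
\begin{gathered}
\|FG\|_k \le C_k(\|F\|_k\|G\|_0 + \|F\|_0\|G\|_k), \\
\|F\circ G\|_k \le C_k(\|F\|_k + \|F\|_1\|G\|_k),\qquad
\|G^{-1}\|_k \le C_k(1+\|G\|_k).
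\end{gathered}
\end{equation}
Here $\|G\|_1$ must be bounded in the second estimate,
and $G$ must be $C^1$-close to the identity in the third.
There are linear operators, bounded in every $C^k$, that extend functions on a disc or
an interval to functions with a fixed compact support~\cite{Seeley}.
There are also linear smoothing operators $S_t$, $t\ge1$, with
\begin{equation}\label{eq:Smoothing}
\|S_tF\|_{k+j} \le C_{k,j}\, t^j\|F\|_k,\qquad
\|F-S_tF\|_k \le C_{k,j}\, t^{-j}\|F\|_{k+j}.
\end{equation}
We choose all these operators so that they commute with the reflection in the origin.

Let $F$ be a function, a form or a vector field on $D$.
Given $\alpha>0$, we set
\[
F^\pm = R_{\pm\alpha}^*F,\qquad
\nabla F = \frac{F^+-F}{\alpha},\qquad
[F] = \frac{1}{2\pi}\int_0^{2\pi}R_\theta^*F\,\rmd\theta .
\]
Thus $\nabla$ is a difference quotient, not a gradient.
We have $[F^\pm]=[F]$.
Since $\nabla F = \int_0^1 R_{t\alpha}^*(\partial_\theta F)\,\rmd t$,
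we also have $\|\nabla F\|_k \le C_k\|F\|_{k+1}$.
\emph{All constants $C$ and $C_k$ in this paper are independent of $\alpha$.}

The rotation angles will be taken in the set
\[
\cA = \big\{ \alpha\in(0,1) : |e^{in\alpha}-1| \ge \alpha/(7n^2) \mbox{ for all } n\ge1 \big\}.
\]
This set accumulates at zero.
Indeed, let $\alpha = 2\pi/(N+\sqrt2)$ with an integer $N\ge5$.
The distance from $p\sqrt2$ to $\Zset$ is at least $1/(4p)$ for every integer $p\ge1$.
Hence the distance from $n\alpha/2\pi$ to $\Zset$ is at least $\alpha/(8\pi n)$,
and so $|e^{in\alpha}-1| \ge \alpha/(2\pi n)$.

\begin{lem}\label{lem:Cohomological}
Let $\alpha\in\cA$ and $[F]=0$.
There is a unique smooth $G=\nabla^{-1}F$ such that $\nabla G=F$ and $[G]=0$.
It satisfies $\|G\|_k \le C_k\|F\|_{k+4}$.
\end{lem}

\begin{proof}
Let $F_n = \frac1{2\pi}\int_0^{2\pi}e^{-in\theta}R_\theta^*F\,\rmd\theta$.
Four integrations by parts give $\|F_n\|_k \le C_kn^{-4}\|F\|_{k+4}$.
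Since $F_n^+ = e^{in\alpha}F_n$, the only solution is
$G = \sum_{n\neq0}\alpha F_n/(e^{in\alpha}-1)$.
\end{proof}

\section{A Lagrangian formulation of the isochrony condition}
\label{sec:Lagrangian}

Let $g_0\in C^\infty(I)$, and let $\Lambda(\alpha,s,s',v,a,a')$ be smooth near the set
of points
\[
(0,x,x,y,g_0(x),g_0(x)),\qquad (x,y)\in D.
\]
Given a small $\alpha>0$ and a function $g$ close to $g_0$,
we consider the discrete Lagrangian
\begin{equation}\label{eq:L}
L(s,s') = \Lambda\Big(\alpha,s,s',\frac{s'-s}{\alpha},g(s),g(s')\Big).
\end{equation}
Its \emph{trajectories} are the sequences $(s_n)$ with
$\partial_2L(s_{n-1},s_n) + \partial_1L(s_n,s_{n+1}) = 0$.
In the applications $s$ is a parameter on a piece of the table, $g$ is the shape of
that piece, and $L$ is essentially a length.
The limit $\alpha\to0$ is described by
\[
\ell(s,v) = \Lambda\big(0,s,s,v,g_0(s),g_0(s)\big),\qquad
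w_0(s,v) = (\Lambda_a+\Lambda_{a'})\big(0,s,s,v,g_0(s),g_0(s)\big).
\]
We regard $\ell$, $w_0$ and their derivatives as functions on $D$ by setting
$(s,v)=(x,y)$.

\begin{defi}\label{defi:Admissible}
The pair $(\Lambda,g_0)$ is \emph{admissible} if, everywhere on $D$,
\[
\ell_{vv}\neq0,\qquad w_0\neq0,\qquad \partial_\theta\ell_v = \ell_s.
\]
It is \emph{symmetric} if $g_0$ is even and $\Lambda$ is invariant under
$(s,s',v)\mapsto(-s,-s',-v)$.
\end{defi}

The third condition says that the Euler--Lagrange equation of $\ell$ is $\ddot s+s=0$.
We fix an admissible pair until the end of Section~\ref{sec:General}.

Our unknown is $U=(g,\chi)\in C^\infty(I)\times C^\infty(D)$, close to $U_0=(g_0,x)$.
We call $U$ \emph{symmetric} if $g$ is even and $\chi(-z)=-\chi(z)$.
We write $\cL=L(\chi,\chi^+)$, and we denote by $L_i$ and $L_{ij}$ the partial
derivatives of $L$ at $(\chi,\chi^+)$.
The sequences $s_n=\chi(R_{n\alpha}z)$ are trajectories for all $z\in D$
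if and only if
\begin{equation}\label{eq:E}
E(U) := L_1+L_2^- = 0.
\end{equation}
This is the \emph{isochrony condition}.
Although $L_1$ and $L_2$ are of order $1/\alpha$, the chain rule gives
\begin{equation}\label{eq:Eexplicit}
E = \Lambda_s + \Lambda_a\,g'(\chi) +
\big(\Lambda_{s'} + \Lambda_{a'}\,g'(\chi^+) - \nabla\Lambda_v\big)^-,
\end{equation}
where the derivatives of $\Lambda$ are evaluated at
$(\alpha,\chi,\chi^+,\nabla\chi,g(\chi),g(\chi^+))$.

We say that a quantity $F$ depending on $U$ and $\alpha$ is \emph{tame} if there is an
integer $m$ such that $\|F\|_k\le C_k(1+\|U\|_{k+m})$ for all $k$,
whenever $\alpha$ and $\|U-U_0\|_m$ are small.
The operations in~(\ref{eq:Calculus}) preserve tameness.
So do derivatives, averages, $F\mapsto F^\pm$, $\nabla$, and, for $\alpha\in\cA$,
$\nabla^{-1}$.

Formula~(\ref{eq:Eexplicit}) shows that $E$ is tame.
It also shows that, as long as $\alpha$, $\|U-U_0\|_4$ and $\|V\|_4$ are small,
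\begin{equation}\label{eq:Taylor}
\|E(U+V)-E(U)-DE(U)V\|_0 \le C\|V\|_2^2.
\end{equation}
In the same range of $\alpha$ and $U$, we have $\|DE(U)V\|_0\le C\|V\|_2$ for every $V$.
Finally, $E(U_0)$ extends smoothly to $\alpha=0$, where it equals
$\ell_s-\partial_\theta\ell_v=0$. Hence
\begin{equation}\label{eq:Start}
\|E(U_0)\|_0\le C\alpha.
\end{equation}

We will use the tame quantities
\[
\psi=(\nabla\chi)^-,\qquad
b=-\alpha^2L_{12}^-,\qquad
w=\Lambda_a+\Lambda_{a'}^-,\qquad
\omega=b\,\rmd\psi\wedge\rmd\chi .
\]
When $\alpha\to0$ and $U\to U_0$, they tend to $y$, $\ell_{vv}$, $w_0$ and
$\ell_{vv}\,\rmd y\wedge\rmd x$, respectively.
So $b$ and $w$ are bounded away from zero, and both $\omega$ and $[\omega]$ are
uniformly nondegenerate.
Vector fields act on functions as derivations.

\begin{lem}\label{lem:Identities}
The following identities hold, whether or not $E(U)=0$.
\begin{enumerate}[(i)]
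\item
$\rmd[\cL]=[E\,\rmd\chi]$.
\item
$\omega=\alpha L_{12}^-\,\rmd\chi^-\wedge\rmd\chi$ and
$\nabla\omega=-\rmd E\wedge\rmd\chi$.
\item
$\rmd[w\,\gamma(\chi)]=[(D_gE\cdot\gamma)\,\rmd\chi]$ for every $\gamma\in C^\infty(I)$.
\item
If $Z$ is a vector field on $D$ and $u=(\nabla Z)^-$, then
\[
D_\chi E\cdot(Z\chi)=ZE-\cK u,\qquad \cK u:=\nabla(b\,u\chi)+b\,u\psi .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\beta=L_2^-\,\rmd\chi$. Then
\begin{equation}\label{eq:dL}
\rmd\cL=L_1\,\rmd\chi+L_2\,\rmd\chi^+=E\,\rmd\chi+\beta^+-\beta .
\end{equation}
Averaging gives~(i).
Since $\chi^-=\chi-\alpha\psi$, we have
$\alpha\,\rmd\beta=\alpha L_{12}^-\,\rmd\chi^-\wedge\rmd\chi=\omega$.
So~(ii) is the exterior derivative of~(\ref{eq:dL}).
The derivative of $[\cL]$ with respect to $g$ in the direction $\gamma$ is
$[\Lambda_a\gamma(\chi)+\Lambda_{a'}\gamma(\chi^+)]=[w\,\gamma(\chi)]$.
So~(iii) is the derivative of~(i) with respect to $g$.

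To prove~(iv), we note that
\begin{align*}
D_\chi E\cdot\eta &= L_{12}^-\,\eta^-+(L_{11}+L_{22}^-)\,\eta+L_{12}\,\eta^+,\\
ZE &= L_{12}^-\,Z\chi^-+(L_{11}+L_{22}^-)\,Z\chi+L_{12}\,Z\chi^+ .
\end{align*}
If $\eta=Z\chi$, then $\eta^\pm=Z^\pm\chi^\pm$.
Besides, $Z^--Z=-\alpha u$ and $Z^+-Z=\alpha u^+$. Therefore
\[
D_\chi E\cdot(Z\chi)-ZE
=\alpha^{-1}\big(b\,u\chi^--(b\,u\chi)^+\big)
=-\nabla(b\,u\chi)-b\,u\psi . \qedhere
\]
\end{proof}

By~(i), the isochrony condition forces $[\cL]$ to be constant.
A change of $\chi$ cannot achieve this to first order, so it must be achieved by
changing $g$.
By~(iii), this leads to the equation of the next section.

\section{On the averaged equation}
\label{sec:Abel}

\begin{pro}\label{pro:Abel}
There is an integer $m_1$ with the following property.
Let $\chi,w\in C^\infty(D)$, with $\|\chi-x\|_{m_1}$ small,
$\|w\|_{m_1}$ bounded, and $|w|$ bounded away from zero.
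For each rotation invariant $f\in C^\infty(D)$, the equation
\[
[w\,\gamma(\chi)]=f
\]
has a solution $\gamma\in C^\infty(I)$ that depends linearly on $f$ and satisfies
\begin{equation}\label{eq:AbelTame}
\|\gamma\|_k\le
C_k\big(\|f\|_{k+3}+(\|\chi\|_{k+m_1}+\|w\|_{k+m_1})\|f\|_3\big),\qquad k\ge0.
\end{equation}
If $\chi(-z)=-\chi(z)$, then $\gamma$ is even.
\end{pro}

\begin{proof}
There are three steps.

\textit{Step 1: Straightening the level curves of $\chi$ while keeping the circles.}
We extend $\chi-x$ to a small function with compact support in $\Rset^2$.
Then $(x,y)\mapsto(\chi,y)$ is a diffeomorphism of $\Rset^2$.
In the coordinates $(s,y)=(\chi,y)$, the function $x^2+y^2$ becomes a function $N(s,y)$
that differs from $s^2+y^2$ by a small function with compact support.
So $N(s,\cdot)$ has a unique minimum, at a point $y_*(s)$.
The function $N_*(s)=N(s,y_*(s))$ is strictly convex and vanishes at its minimum
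$s_0=\chi(0)$.
Taylor's formula with integral remainder gives
\[
N(s,y)=(s-s_0)^2c_1(s)+(y-y_*(s))^2c_2(s,y),
\]
where $c_1$ and $c_2$ are smooth and $C^1$-close to $1$. We define
\[
\kappa(s)=(s-s_0)\sqrt{c_1(s)},\qquad
\xi=\kappa(\chi),\qquad
\zeta=(y-y_*(\chi))\sqrt{c_2(\chi,y)} .
\]
The map $(x,y)\mapsto(\xi,\zeta)$ is $C^1$-close to the identity on $D$,
and $\xi^2+\zeta^2=x^2+y^2$.
So it is a diffeomorphism of $D$ that preserves every circle centred at the origin.
Let $\Theta$ be its inverse and
\[
W=(w\circ\Theta)\det D\Theta .
\]
Since the radius is preserved, the angular measure on each circle is transformed by the
factor $\det D\Theta$. Hence, if $\gamma=G\circ\kappa$,
\[
[w\,\gamma(\chi)]=[WG],
\]
where $WG$ stands for the function $W(\xi,\zeta)G(\xi)$ on $D$.

The function $W$ is bounded away from zero.
Only a fixed number of derivatives has been lost so far.
By~(\ref{eq:Calculus}), if $m_1$ is large enough, then
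\begin{equation}\label{eq:WTame}
\|\kappa\|_k+\|W\|_{k+3}\le C_k(\|\chi\|_{k+m_1}+\|w\|_{k+m_1}).
\end{equation}
If $\chi$ is odd, then $N$ is even, $s_0=0$, and $\kappa$ is odd.

\textit{Step 2: Solving $[WG]=f$ with $G$ even.}
Given $F\in C^\infty(D)$ and $|t|\le\rho$, let
\[
\cM F(t)=\frac{t}{2\pi}\iint_{|z|<1}\frac{F(tz)}{\sqrt{1-|z|^2}}\,\rmd z,\qquad
\cB F=(\cM F)' .
\]
The function $\cB F$ is smooth and even, and $\|\cB F\|_0\le C\|F\|_1$.
For $t>0$ we have $\cM F(t)=\int_0^t[F](r)\,r\,(t^2-r^2)^{-1/2}\rmd r$,
which is the Abel transform of $[F]$.
That transform is injective, so $\cB F=0$ if and only if $[F]=0$.
Thus we have to solve $\cB(WG)=\cB f$.

We extend $W$ smoothly beyond $D$ and set, for $p\ge0$,
\[
\overline W(\xi,p)=\frac1\pi\int_{-\pi/2}^{\pi/2}W(\xi,\sqrt p\,\sin\phi)\,\rmd\phi .
\]
An integration by parts gives
\[
\partial_p\overline W(\xi,p)=\frac1{2\pi}\int_{-\pi/2}^{\pi/2}
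W_{\zeta\zeta}(\xi,\sqrt p\,\sin\phi)\cos^2\phi\,\rmd\phi .
\]
So $|\partial_p\overline W|\le C\|W\|_2$ when $\xi^2+p\le\rho^2$.
Repeating the computation shows that $\overline W$ is smooth up to $p=0$,
and we extend it smoothly to $p<0$.
Integrating first in $\zeta$, we find
$\cM(WG)(t)=\frac12\int_{-t}^tG(\xi)\,\overline W(\xi,t^2-\xi^2)\,\rmd\xi$.
Therefore
\begin{equation}\label{eq:Volterra}
\cB(WG)(t)=\frac{W(t,0)G(t)+W(-t,0)G(-t)}2
+t\int_{-t}^tG(\xi)\,\partial_p\overline W(\xi,t^2-\xi^2)\,\rmd\xi .
\end{equation}
In particular, for any weight $W$ and any $G$, even or not,
\begin{equation}\label{eq:Upper}
\|\cB(WG)\|_0\le C\|W\|_2\|G\|_0 .
\end{equation}

If $G$ is even, then the first term in~(\ref{eq:Volterra}) is $G(t)$ times
$(W(t,0)+W(-t,0))/2$.
This factor is bounded away from zero, because $W$ has constant sign.
So $\cB(WG)=\cB f$ is a Volterra equation of the second kind on $[0,\rho]$,
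and it has a unique continuous solution.
The even extension of this solution satisfies the equation on $[-\rho,\rho]$.
It is smooth there, because the integral term gains one derivative.
Gronwall's inequality also gives
\begin{equation}\label{eq:Lower}
\|G\|_0\le C\|\cB(WG)\|_0\qquad\mbox{for every even $G$}.
\end{equation}
Thus our solution satisfies $\|G\|_0\le C\|f\|_1$.

\textit{Step 3: Estimating the derivatives.}
Differentiating the kernel in~(\ref{eq:Volterra}) would cost two derivatives of $W$
each time, which is too much.
We use instead the Laplacian $\Delta$, which commutes with averaging.
For $k\ge1$,
\[
\Delta^k(WG)=WG^{(2k)}+\sum_{j<2k}W_jG^{(j)},
\]
where $W_j$ is a linear combination of derivatives of $W$ of order $2k-j$.
Since $[\Delta^k(WG)]=\Delta^kf$, we get
\[
\cB(WG^{(2k)})=\cB(\Delta^kf)-\sum_{j<2k}\cB(W_jG^{(j)}).
\]
The function $G^{(2k)}$ is even. By~(\ref{eq:Lower}) and~(\ref{eq:Upper}),
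\[
\|G^{(2k)}\|_0\le C_k\Big(\|f\|_{2k+1}+\sum_{j<2k}\|W\|_{2k-j+2}\|G\|_j\Big).
\]
By interpolation, each term of the sum is at most
\[
C_k\big(\|W\|_{2k+2}\|G\|_0\big)^{1-j/2k}\big(\|W\|_2\|G\|_{2k}\big)^{j/2k}.
\]
As $j<2k$ and $\|W\|_2$ is bounded, Young's inequality lets us absorb $\|G\|_{2k}$
in the left-hand side. Hence
\[
\|G\|_{2k}\le C_k\big(\|f\|_{2k+1}+\|W\|_{2k+2}\|f\|_1\big).
\]
Finally, we extend $G$ to an even function on $\Rset$ and set $\gamma=G\circ\kappa$.
Estimate~(\ref{eq:AbelTame}) follows from~(\ref{eq:Calculus}) and~(\ref{eq:WTame}).
If $\chi$ is odd, then $\kappa$ is odd and $\gamma$ is even.
\end{proof}

\section{The isochrony condition in the general case}
\label{sec:General}

We first solve the linearized equation up to a quadratic error.

\begin{pro}\label{pro:Newton}
There are an integer $m\ge4$ and a number $\delta>0$ with the following property.
If $\alpha\in\cA$, $\alpha\le\delta$ and $\|U-U_0\|_m\le\delta$,
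then there is $V\in C^\infty(I)\times C^\infty(D)$ such that, with $E=E(U)$,
\begin{enumerate}[(i)]
\item
$\|E\|_k+\|V\|_k\le C_k(1+\|U\|_{k+m})$ for all $k\ge0$;
\item
$\|V\|_2\le C\|E\|_m$; and
\item
$\|E+DE(U)V\|_0\le C\|E\|_m^2$.
\end{enumerate}
If $(\Lambda,g_0)$ and $U$ are symmetric, so is $V$.
\end{pro}

\begin{proof}
\textit{Step 1: The correction of the table.}
Let $J=[\cL]-[\cL](0)$.
By item~(i) of Lemma~\ref{lem:Identities}, $J$ is the primitive of $[E\,\rmd\chi]$
that vanishes at the origin.
Proposition~\ref{pro:Abel} gives $\gamma$ such that $[w\,\gamma(\chi)]=-J$.
Let $E_1=E+D_gE\cdot\gamma$.
Items~(i) and~(iii) of Lemma~\ref{lem:Identities} imply that
\begin{equation}\label{eq:E1}
[E_1\,\rmd\chi]=0 .
\end{equation}

\textit{Step 2: The correction of the conjugacy.}
Let $e$ be the vector field defined by $\iota_e\omega=E_1\,\rmd\chi$.
Since $\omega=b\,\rmd\psi\wedge\rmd\chi$, this means that $e\chi=0$ and
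$b\,e\psi=E_1$. Hence $\cK e=E_1$.
We set
\[
u=e-[e],\qquad Z=(\nabla^{-1}u)^+,\qquad V=(\gamma,Z\chi).
\]
Then $(\nabla Z)^-=u$, and item~(iv) of Lemma~\ref{lem:Identities} gives
\begin{equation}\label{eq:Residual}
E+DE(U)V=E_1+ZE-\cK(e-[e])=ZE+\cK[e].
\end{equation}

\textit{Step 3: The estimates.}
The objects $J$, $\gamma$, $E_1$, $e$, $Z$ and $V$ are obtained from $U$ by finitely
many operations that preserve tameness, Proposition~\ref{pro:Abel} included.
This proves~(i).
For fixed $U$, they are also obtained from $E$ by linear operators with a fixed loss of
derivatives. So, if $m$ is large enough,
\[
\|V\|_2+\|Z\|_0+\|e\|_1\le C\|E\|_m .
\]
This proves~(ii), and bounds the term $ZE$ in~(\ref{eq:Residual}) as required.

It remains to see that $[e]$ is quadratically small.
Item~(ii) of Lemma~\ref{lem:Identities} gives
$\omega-[\omega]=-\nabla^{-1}(\rmd E\wedge\rmd\chi)$,
so $\|\omega-[\omega]\|_1\le C\|E\|_6$.
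By~(\ref{eq:E1}), $[\iota_e\omega]=0$. Therefore
\[
\iota_{[e]}[\omega]=\big[\iota_e[\omega]\big]=-\big[\iota_e(\omega-[\omega])\big].
\]
Since $[\omega]$ is uniformly nondegenerate, $\|[e]\|_1\le C\|e\|_1\|E\|_6$.
Now~(iii) follows from $\|\cK[e]\|_0\le C\|[e]\|_1$.

In the symmetric case $\gamma$ is even, $E$ and $E_1$ are odd, and the vector fields
$e$ and $Z$ are invariant under $z\mapsto-z$. So $Z\chi$ is odd.
\end{proof}

\begin{thm}\label{thm:General}
Let $(\Lambda,g_0)$ be admissible.
For every small enough $\alpha\in\cA$, the isochrony condition~(\ref{eq:E}) has a smooth
solution $U=(g,\chi)$ such that
\[
\|U-U_0\|_k\le C_k\,\alpha^{1/10},\qquad k\ge0 .
\]
The map $(\chi,\chi^+):D\to\Rset^2$ is an embedding.
If $(\Lambda,g_0)$ is symmetric, so is $U$.
\end{thm}

\begin{proof}
We use the iteration of Nash and Moser with an approximate right
inverse~\cite{Moser,Zehnder}.
We give the details, since uniformity in $\alpha$ is essential. Let
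\[
t_0=\alpha^{-1/(20m)},\qquad t_{n+1}=t_n^{3/2},\qquad U_{n+1}=U_n+S_{t_n}V_n,
\]
where $V_n$ is given by Proposition~\ref{pro:Newton} at $U_n$.
Let $\mathsf E_n=E(U_n)$. We prove by induction that
\begin{equation}\label{eq:Induction}
\|U_n-U_0\|_m\le\delta,\qquad \|\mathsf E_n\|_0\le t_n^{-10m}.
\end{equation}
This holds for $n=0$ by~(\ref{eq:Start}), because $t_0^{-10m}=\alpha^{1/2}$.
Suppose that it holds up to the index $n$.

\textit{Step 1: The high norms.}
By~(\ref{eq:Smoothing}) and item~(i) of Proposition~\ref{pro:Newton},
\[
1+\|U_{j+1}\|_{k+m}\le C_kt_j^m(1+\|U_j\|_{k+m}),\qquad j\le n.
\]
So the quantity $t_j^{-3m}(1+\|U_j\|_{k+m})$ is multiplied at the $j$-th step by at most
$C_kt_j^{-m/2}$.
The product $\prod_j\max(1,C_kt_j^{-m/2})$ is bounded uniformly for $t_0\ge2$.
Hence
\begin{equation}\label{eq:High}
\|\mathsf E_j\|_k+\|V_j\|_k\le C_kt_j^{3m},\qquad j\le n,\quad k\ge0,
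\end{equation}
with constants independent of $n$.

\textit{Step 2: The size of the corrections.}
Interpolating between the orders $0$ and $10m$ gives
$\|\mathsf E_j\|_m\le Ct_j^{-9m}t_j^{3m/10}\le Ct_j^{-8m}$.
So $\|V_j\|_2\le Ct_j^{-8m}$.
Interpolating again, between the orders $0$ and $2k$,
\begin{equation}\label{eq:Corrections}
\|U_{j+1}-U_j\|_k\le C_k\|V_j\|_k\le C_kt_j^{-4m}t_j^{3m/2}\le C_kt_j^{-2m}.
\end{equation}
Adding these bounds for $k=m$ proves the first part of~(\ref{eq:Induction})
for $n+1$, if $\alpha$ is small.

\textit{Step 3: The new error.}
By~(\ref{eq:Taylor}) and item~(iii) of Proposition~\ref{pro:Newton},
\[
\|\mathsf E_{n+1}\|_0\le
C\big(\|\mathsf E_n\|_m^2+\|V_n-S_{t_n}V_n\|_2+\|S_{t_n}V_n\|_2^2\big).
\]
The middle term is at most $Ct_n^{-19m}\|V_n\|_{19m+2}$.
By~(\ref{eq:High}) and Step~2, the right-hand side is at most $Ct_n^{-16m}$.
This is less than $t_n^{-15m}=t_{n+1}^{-10m}$ if $\alpha$ is small.
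The induction is complete.

By~(\ref{eq:Corrections}), $U_n$ converges in every $C^k$ to a solution $U$,
and $\|U-U_0\|_k\le C_kt_0^{-2m}=C_k\alpha^{1/10}$.
The map $(\chi,\nabla\chi)$ is $C^1$-close to the identity,
so $(\chi,\chi^+)=(\chi,\chi+\alpha\nabla\chi)$ is an embedding.
Every step preserves the symmetry.
\end{proof}

\begin{remark}
For this solution $[\cL]$ is constant, by Lemma~\ref{lem:Identities}.
So all the trajectories of an island constructed below have the same mean length per
bounce as its centre.
This is the counterpart of the common length of the polygons in a Poncelet family.
\end{remark}

\section{The thin case}
\label{sec:Thin}

A trajectory that bounces across a thin table moves slowly along it.
Its slow motion is that of a geodesic on a surface of revolution whose profile is the
width of the table.
Since all great circles close, the width $\cos x_1$ is isochronous in the limit.
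Theorem~\ref{thm:General} makes this exact.

\begin{thm}\label{thm:Thin}
For every $\varepsilon>0$ there is an oval, symmetric with respect to both coordinate
axes, with an isochronous island $\cD$ of period two such that
\[
\meas\big(\cD\cup T(\cD)\big)>(1-\varepsilon)\meas\cP .
\]
\end{thm}

\begin{proof}
We fix $\rho$ so large that $(1+\rho^2)^{-1/2}<\varepsilon/2$.

\textit{Step 1: The Lagrangian.}
Let $(x_1,x_2)$ be Cartesian coordinates. We consider the two arcs
\begin{equation}\label{eq:Arcs}
x_1=\arctan s,\qquad x_2=\pm\alpha g(s)/2 .
\end{equation}
The distance between the point $s$ on one arc and the point $s'$ on the other is
$\alpha L(s,s')$, where $L$ has the form~(\ref{eq:L}) with
\[
\Lambda=\sqrt{M(s,s')^2v^2+(a+a')^2/4},\qquad
M(s,s')=\frac{\arctan s'-\arctan s}{s'-s}.
\]
We take $g_0(s)=(1+s^2)^{-1/2}=\cos x_1$.
Writing $A=\sqrt{1+s^2+v^2}$, we get
\[
\ell=\frac{A}{1+s^2},\qquad
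\ell_v=\frac{v}{A(1+s^2)},\qquad
\ell_{vv}=\frac1{A^3},\qquad
w_0=\frac{g_0}{\ell}>0 .
\]
Since $\partial_\theta A=0$, we find
\[
\partial_\theta\ell_v=-\frac{s(1+s^2)+2sv^2}{A(1+s^2)^2}=\ell_s .
\]
So $(\Lambda,g_0)$ is admissible on $D$, however large $\rho$ is.
It is also symmetric.
Let $(g,\chi)$ be the solution given by Theorem~\ref{thm:General} for a small
$\alpha\in\cA$.
Then $\chi(D)\subset[-3\rho/2,3\rho/2]$.
We multiply $g-g_0$ by a fixed even cutoff function that equals one near this interval
and is supported in the interior of $I$.
Equation~(\ref{eq:E}) still holds.

\textit{Step 2: The oval.}
We round off the two corners of the lens $|x_2|\le\frac12\cos x_1$, $|x_1|\le\pi/2$.
This gives a fixed oval inside the lens that is symmetric with respect to both axes and
contains the arcs $x_2=\pm\frac12g_0(\tan x_1)$, $\tan x_1\in I$.
We replace $g_0$ by $g$ on these arcs.
The curvature stays positive if $\alpha$ is small, because $\|g-g_0\|_2\to0$.
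Then we apply the linear map $(x_1,x_2)\mapsto(x_1,\alpha x_2)$.
The result is a symmetric oval $Q$ that contains the arcs~(\ref{eq:Arcs}) for $s\in I$.
Its length is at most $2\pi+{\rm O}(\alpha)$, so
\[
\meas\cP\le4\pi+{\rm O}(\alpha).
\]

\textit{Step 3: The island.}
Let $\Phi(z)\in\cP$ be the chord from the point $\chi(z)$ of the upper arc to the point
$\chi^+(z)$ of the lower arc.
By~(\ref{eq:E}), the points $\chi(R_{n\alpha}z)$, taken alternately on the two arcs,
form a billiard trajectory.
So $T^2\circ\Phi=\Phi\circ R_{2\alpha}$, and $\cD=\Phi(D)$ is an isochronous island of
period two.
By item~(ii) of Lemma~\ref{lem:Identities},
\[
\meas\cD=\iint_D\alpha\,|L_{12}\,\rmd\chi\wedge\rmd\chi^+|=\iint_D|\omega| .
\]
As $\alpha\to0$, this tends to
\[
\iint_D\frac{\rmd x\,\rmd y}{(1+x^2+y^2)^{3/2}}
=2\pi\Big(1-\frac1{\sqrt{1+\rho^2}}\Big)>2\pi(1-\varepsilon/2).
\]
The disc $T(\cD)$ has the same measure and is disjoint from $\cD$.
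The theorem follows by taking $\alpha$ small enough.
\end{proof}

\begin{cor}
For every $\varepsilon>0$ there is an oval such that the closure of the set of periodic
points of its billiard map has measure less than $\varepsilon\meas\cP$.
\end{cor}

\section{The glancing case}
\label{sec:Glancing}

We now turn to arbitrary ovals.
We first show that a piece of a Poncelet family can be turned into an isochronous island.
Then we show that such pieces can be created in any oval.

A \emph{loop} of period $q$ at $P_0\in Q$ is a polygon with $q$ sides, inscribed in $Q$,
that starts and ends at $P_0$.
We require that the other $q-1$ vertices differ from $P_0$ and obey the reflection law.
Take a point $P\in\Rset^2$ near $P_0$ and a direction $\vartheta$ near that of the first
side.
We reflect the corresponding ray $q-1$ times, and denote by $d(P,\vartheta,P')$ the signed
distance from a point $P'$ to the last line.
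The loop is \emph{nondegenerate} if $\partial_\vartheta d\neq0$ at it.

In that case the equation $d=0$ defines $\vartheta(P,P')$.
So we get a polygonal line from $P$ to $P'$, for all $P,P'\in\Rset^2$ near $P_0$.
Let $h(P,P')$ be its length.
Its gradient in $P$ is minus the initial unit direction,
and its gradient in $P'$ is the final unit direction.
The gradient of $\vartheta$ in $P'$ is nonzero and normal to the last side. Hence
\begin{equation}\label{eq:Twist}
D_1D_2h(P_0,P_0)(\tau,\tau)\neq0
\end{equation}
for every vector $\tau$ transversal to the first and last sides.
The function $h$ does not change if we modify $Q$ very close to $P_0$.

\begin{defi}
An oval $Q$ has a \emph{Poncelet arc} of period $q$ at $P_0$ if it has a nondegenerate
loop of period $q$ at $P_0$ and $h(P,P)$ is constant for $P\in Q$ near $P_0$.
\end{defi}

\begin{pro}\label{pro:Island}
Suppose that $Q$ has a Poncelet arc of period $q$ at $P_0$.
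Then there are ovals arbitrarily $C^\infty$-close to $Q$, and equal to $Q$ outside an
arbitrarily short arc around $P_0$, that have an isochronous island of period $q$.
The trajectories of the island are arbitrarily close to the loop.
\end{pro}

\begin{proof}
Let $P(s)$ be a parametrization of $Q$ with $P(0)=P_0$, and let $n(s)$ be the inner unit
normal. We write
\[
\tilde h(s,a,s',a')=h\big(P(s)+a\,n(s),\,P(s')+a'n(s')\big),\qquad
h_0(s,s')=\tilde h(s,0,s',0).
\]
Let $c(s)$ be a primitive of $\partial_2h_0(s,s)$.
Since $h_0(s,s)$ is constant, Taylor's formula gives
\[
h_0(s,s')=h_0(0,0)+c(s')-c(s)+\tfrac12M(s,s')(s'-s)^2
\]
with $M$ smooth.
By~(\ref{eq:Twist}), $M(0,0)=-\partial_1\partial_2h_0(0,0)\neq0$.
We choose the parameter $s$ so that $M(s,s)$ is a constant $\mu=\pm1$.

Next we replace $Q$ near $P_0$ by the curve $P(s)+\alpha^2g(s)n(s)$.
The length between two points of the new curve is
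\[
h_0(0,0)+c(s')-c(s)+\alpha^2L(s,s'),
\]
where $L$ has the form~(\ref{eq:L}) with
\[
\Lambda=\tfrac12M(s,s')v^2+
\alpha^{-2}\big(\tilde h(s,\alpha^2a,s',\alpha^2a')-h_0(s,s')\big).
\]
This function is smooth at $\alpha=0$.
The terms $c(s')-c(s)$ do not affect the trajectories.
The function $w_0(s)=(\tilde h_a+\tilde h_{a'})(s,0,s,0)$ is minus the sum of the sines
of the two angles that the loop at $P(s)$ makes with $Q$, so it does not vanish.
We take $g_0(s)=-\mu s^2/(2w_0(s))$. Then
\[
\ell(s,v)=\tfrac12\mu v^2+w_0(s)g_0(s)=\tfrac12\mu(v^2-s^2),
\]
and $(\Lambda,g_0)$ is admissible for every small $\rho$.

We fix $\rho$ and apply Theorem~\ref{thm:General}.
We multiply $g$ by a fixed cutoff function that equals one near $[-3\rho/2,3\rho/2]$ and
is supported in the interior of $I$.
All the norms of $g$ are bounded uniformly in $\alpha$,
so the new curve tends to $Q$ in the $C^\infty$ topology as $\alpha\to0$.
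In particular, it is an oval.

Let $\Phi(z)$ be the first side of the polygonal line from the point $\chi(z)$ to the
point $\chi^+(z)$.
By~(\ref{eq:Twist}), $\Phi$ is an embedding.
By~(\ref{eq:E}), consecutive polygonal lines obey the reflection law where they meet.
Hence $T^q\circ\Phi=\Phi\circ R_\alpha$.
The other $q-1$ vertices lie outside the modified arc,
so the first $q$ iterates of $\Phi(D)$ are disjoint.
\end{proof}

\begin{example}
Let $Q$ be an ellipse, and let a confocal ellipse inside it satisfy a Cayley condition.
Its tangent trajectories are periodic and have the same length.
They fill an invariant graph of a twist map, so they have no conjugate points.
Thus $Q$ has a Poncelet arc at each of its points.
For instance, the caustic parameter $\lambda=ab/(a+b)$ of the ellipse
$x_1^2/a+x_2^2/b=1$ gives period four~\cite[Table 1]{RR}.
So this ellipse is a $C^\infty$ limit of ovals with an isochronous island of period four.
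\end{example}

Non-elliptic tables with families of periodic trajectories are known;
see, for instance,~\cite{BZ}.
We need a local version that applies to every oval.

\begin{lem}\label{lem:Arc}
Let $Q$ be an oval and $P_0\in Q$.
For all large $q$ there is an oval $Q_q$ with a Poncelet arc of period $q$ at $P_0$,
such that $Q_q\to Q$ in the $C^\infty$ topology and $Q_q=Q$ outside an arc of length
${\rm O}(q^{-3})$ around $P_0$.
The loop winds once around $Q_q$, and its sides and its angles with $Q_q$ are
${\rm O}(1/q)$.
\end{lem}

\begin{proof}
We consider sequences of maps indexed by $q$, defined at least on balls of radius $q^{-C}$
for some $C$.
Such a sequence is \emph{moderate} if each of its $C^k$ norms is bounded by a power of $q$.
It is \emph{negligible} if each of them is ${\rm O}(q^{-N})$ for all $N$.
Compositions of moderate maps are moderate, after increasing $C$.
The same holds for the solution of a moderate implicit equation, if the inverse of its
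Jacobian at the base point is bounded by a power of $q$.
We write $\asymp$ for equality up to factors bounded above and below.

\textit{Step 1: The loops of $Q$ almost obey the reflection law.}
We use the coordinates of Theorem~\ref{thm:NormalForm} and set $\hat Y=qY$.
For $1/2\le\hat Y\le2$, the map $T$ differs from $(X+\hat Y/q,\hat Y)$ by a negligible term.
In particular, it is the identity plus ${\rm O}(1/q)$ in every $C^k$.
By the discrete Gronwall inequality, for $2/3\le\hat Y\le3/2$ its first $q$ iterates are
bounded in every $C^k$, and
\[
T^j(X,\hat Y)=(X+j\hat Y/q,\hat Y)+\mbox{negligible},\qquad 0\le j\le q,
\]
uniformly in $j$.

The fibre over a point $\sigma\in Q$ is a curve $X=X_\sigma(\hat Y/q)$,
with $X_\sigma$ smooth and independent of $q$.
So the condition that $T^q$ return to the same fibre after one turn has a unique solution,
and this solution is $\hat Y=1+\mbox{negligible}$.
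We obtain a loop at each point of $Q$, with the following properties.
\begin{itemize}
\item
Its initial and final angles $\varphi_0$ and $\varphi_q$ are $\asymp1/q$,
and $\varphi_q-\varphi_0$ is a negligible function of $\sigma$.
\item
Its sides and its other angles are ${\rm O}(1/q)$,
and its other vertices are at distance at least $1/(Cq)$ from the base point.
\item
The last impact point $\sigma_q$ satisfies
$|\partial\sigma_q/\partial\varphi_0|\asymp q$.
\end{itemize}

\textit{Step 2: The function $h$ is moderate.}
The first side of the loop at $P_0$ crosses $Q$ at an angle $\asymp1/q$.
So the point of $\cP$ at which the line through $P$ with direction $\vartheta$ enters the
table is a moderate function of $(P,\vartheta)$.
By Step~1, $d$ is moderate.
At the loop,
\[
|\partial_\vartheta d|=|\partial\sigma_q/\partial\varphi_0|\sin\varphi_q\asymp1 .
\]
Hence the loop is nondegenerate, and $\vartheta(P,P')$ and $h(P,P')$ are moderate.

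\textit{Step 3: The new oval.}
Let $H(P)=h(P,P)$.
The derivative of $H$ along $Q$ is $\cos\varphi_q-\cos\varphi_0$, which is negligible.
Its inner normal derivative is $-(\sin\varphi_0+\sin\varphi_q)$, of size $\asymp1/q$.
So the level curve $H=H(P_0)$ is the normal graph of a moderate function $\nu(\sigma)$ over
an arc of $Q$ of length $q^{-C}$ centred at $P_0$. We may assume that $C\ge3$.
Moreover, $\|\nu\|_0={\rm O}(q^{-N})$ for all $N$, so $\nu$ is negligible by interpolation.

We multiply $\nu$ by a cutoff function at scale $q^{-C}$.
The product is still negligible, and we let $Q_q$ be its normal graph.
The other vertices of the loop lie outside the modified arc,
so $Q_q$ has the same loop at $P_0$ and the same function $h$.
By construction, $H$ is constant on $Q_q$ near $P_0$.
\end{proof}

\begin{thm}\label{thm:Dense}
Let $Q$ be an oval and let $\Gamma$ be an open arc of $Q$.
Every $C^\infty$ neighbourhood of $Q$ contains an oval that coincides with $Q$ outside
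$\Gamma$ and has infinitely many isochronous islands with pairwise disjoint orbits.
The closure of the union of these orbits contains the circle $\{\varphi=0\}$.
\end{thm}

\begin{proof}
We describe all curves as normal graphs over $Q$, and we identify their arcs with arcs of
$Q$. Fix an integer $r\ge2$ and a small $\varepsilon>0$.
We construct ovals $Q^{(n)}$ and nested open arcs $\Gamma_n$, starting from $Q^{(0)}=Q$ and
$\Gamma_0=\Gamma$.

Given $Q^{(n-1)}$ and $\Gamma_{n-1}$, we apply Lemma~\ref{lem:Arc} at a point of
$\Gamma_{n-1}$, and then Proposition~\ref{pro:Island}.
This gives an oval $Q^{(n)}$ that coincides with $Q^{(n-1)}$ outside $\Gamma_{n-1}$ and is
within $2^{-n}\varepsilon$ of it in $C^{r+n}$.
It has an isochronous island $\cD_n$ whose trajectories have rotation number $1/q_n$.
We take $q_n$ larger than the previous periods, and so large that the sides and the angles
of the central trajectory are smaller than $1/n$.
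That trajectory has finitely many impact points.
So, after replacing $\cD_n$ by a smaller concentric disc, there is an open arc
$\Gamma_n\subset\Gamma_{n-1}$ whose closure is not hit by any trajectory of $\cD_n$.

The ovals $Q^{(n)}$ converge in the $C^\infty$ topology to a curve within $\varepsilon$ of
$Q$ in $C^r$, which is an oval if $\varepsilon$ is small.
It coincides with $Q^{(n)}$ outside $\Gamma_n$, so every $\cD_n$ is an isochronous island
of the limit oval.
The orbits of these islands are disjoint, because their rotation numbers are different.
The central trajectories accumulate at every point of $\{\varphi=0\}$.
\end{proof}

\begin{cor}
There is a $C^\infty$-dense set of ovals with the following two properties.
\begin{enumerate}[(i)]
\item
The periodic points of the billiard map are not dense in the phase space.
\item
The billiard map has a first integral that is $C^\infty$ on the closed cylinder
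$Q\times[0,\pi]$ and is not constant on any neighbourhood of any point of
$\{\varphi=0\}$.
\end{enumerate}
\end{cor}

\begin{proof}
We take the ovals of Theorem~\ref{thm:Dense}. The first property is clear.
For each island we take a smooth first integral that is supported in its orbit and is not
constant near its centre.
Their sum, with nonzero coefficients that decrease fast enough, has the second property.
\end{proof}

We finish with a problem that our method does not settle.
If the isochronous islands of some oval were dense in its phase space, the last proof would
give a smooth first integral with nonzero differential on an open dense set.
That oval would not be an ellipse, but it would be integrable in a usual smooth sense.
We do not know whether such an oval exists.

\end{document}
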